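\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Spectral rigidity with two reflectional symmetries]{Spectral rigidity of strictly convex domains with the symmetries of an ellipse}
\author{Claude}
\date{Autonomous unpublished manuscript}

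\begin{document}

\begin{abstract}
We prove that every smooth strictly convex planar domain with two perpendicular axes of symmetry is Dirichlet spectrally rigid within this class. No analyticity, genericity, or closeness to an ellipse is assumed, and the deformations need only be continuous. This follows from a planar version of Borg's theorem: such a domain is determined by its even and its odd Dirichlet spectrum. The proof resembles the scheme of Hezari \cite{He} and De Simoi--Kaloshin--Wei \cite{DKW}, but we use the wave and heat traces twisted by a reflection, and the smooth part of the wave trace instead of its singularities.
\end{abstract}

\maketitle

\section{Introduction}

A smooth strictly convex planar domain is expected to have no isospectral deformations other than rigid motions. Colin de Verdi\`ere \cite{CdV} proved a length spectral version of this for analytic domains with the symmetries of an ellipse. For smooth domains with these symmetries the problem has remained open, except near a circle \cite{DKW, HZ2} or near an ellipse \cite{HZ1, FKS}. In this paper we settle it for the Dirichlet spectrum.

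Let $\cS$ be the class of smooth strictly convex\footnote{The domain is bounded, and its boundary is $C^\infty$ with positive curvature.} planar domains that are invariant under the reflection $\cR(x,y)=(x,-y)$. Let $\cS_2\subset\cS$ consist of those that are also symmetric about the $y$-axis. We write $\Spec(\Omega)$ for the Dirichlet spectrum, with multiplicities.

\begin{theo}\label{main}
Let $\{\Omega_r\}_{r\in[0,1]}$ be a family in $\cS_2$ that is continuous for the Hausdorff distance. If $\Spec(\Omega_r)=\Spec(\Omega_0)$ for all $r$, then $\Omega_r=\Omega_0$ for all $r$.
\end{theo}

For $\Omega\in\cS$ the spectrum is the union of $\Spec^+(\Omega)$ and $\Spec^-(\Omega)$, which come from the eigenfunctions that are even and odd under $\cR$. These are the spectra of the upper half of $\Omega$ with the Neumann and the Dirichlet condition on its flat side. An isospectral deformation preserves each of them, so Theorem \ref{main} is a consequence of part (a) of the next theorem. To state it, we write
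$$\Omega=\{(x,y):\ |y|<H,\ f^-(y)<x<f^+(y)\}.$$
We call the graphs of $f^-$ and $f^+$ the left and right arcs, and $(f^+(0),0)$ the marked point.

\begin{theo}\label{Borg}
Suppose that $\Spec^+(\Omega_0)=\Spec^+(\Omega_1)$ and $\Spec^-(\Omega_0)=\Spec^-(\Omega_1)$. Then $\Omega_0=\Omega_1$ in each of the following cases:
\begin{itemize}
\item[(a)] $\Omega_0,\Omega_1\in\cS_2$.
\item[(b)] $\Omega_0,\Omega_1\in\cS$ and they have the same left arc.
\end{itemize}
\end{theo}

The two domains are not assumed to be close to each other. In fact they are determined layer by layer. Let $u_j$ be a real orthonormal basis of Dirichlet eigenfunctions, with $-\Delta u_j=\lambda_j^2u_j$ and $u_j\circ\cR=\ep_ju_j$. The twisted wave trace is the tempered distribution
$$W_\Omega(T)=\Tr\big(\cR\cos T\sqrt{-\Delta_\Omega}\big)=\sum_j\ep_j\cos\lambda_jT .$$

\begin{theo}\label{local}
Let $\Omega_0,\Omega_1$ be as in case (a) or (b), with no assumption on their spectra, and let $0<Y\le\min(H_0,H_1)$. Then $W_{\Omega_0}=W_{\Omega_1}$ on $(-2Y,2Y)$ if and only if the two domains coincide in the strip $|y|<Y$.
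\end{theo}

Our argument resembles Hezari's proof of Robin spectral rigidity \cite{He}. There the wave trace yields a linear operator on symmetric boundary functions, built from orbits that creep along the boundary. As in \cite{DKW}, it is injective because its diagonal part dominates the rest. The heat trace then supplies information that is missing at the marked point. Here the domain is the unknown, and instead of periodic orbits we use the billiard paths that join a point to its mirror image. The operator then becomes causal. Domination is needed only near the marked point, where every strictly convex curve looks like a circle, and this is why no smallness assumption appears.

\textbf{Historical background.} Kac's question \cite{Ka} has a negative answer for polygons \cite{GWW}. Isospectral sets of smooth planar domains are compact \cite{OPS}, and Sarnak \cite{Sa} conjectured that they consist of isolated domains. Zelditch proved spectral determination within generic classes of analytic domains with two symmetries \cite{Z1} or one \cite{Z2}.

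In the smooth category, Hezari--Zelditch showed that ellipses are infinitesimally rigid in $\cS_2$ \cite{HZ1}, and that ellipses of small eccentricity are spectrally determined \cite{HZ2}. Koval \cite{Ko} proved local uniqueness for almost every ellipse, and Popov--Topalov \cite{PT} obtained rigidity results by KAM methods. De Simoi--Kaloshin--Wei \cite{DKW} proved length spectral rigidity in $\cS$ near a circle, which gives Laplace spectral rigidity there by \cite{HZ2}. The closest earlier work is that of Fierobe--Kaloshin--Sorrentino \cite{FKS}, who proved length spectral rigidity in $\cS_2$ near each ellipse. To our knowledge Theorem \ref{main} is the first result that covers all of $\cS_2$. We make no claim about the length spectrum or the Neumann spectrum.

Theorems \ref{Borg}(a), \ref{Borg}(b) and \ref{local} are planar analogues of the one-dimensional theorems of Borg \cite{Bo}, Hochstadt--Lieberman \cite{HL} and Simon \cite{Si}. The analogy between $\cS_2$ and Borg's problem is pointed out in the survey \cite{Z3}. Traces twisted by an isometry are classical; see \cite{Do}.

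\section{Trace invariants twisted by the reflection}

Let $s$ be the counter-clockwise arc-length on $\partial\Omega$, measured from the marked point, so that $\cR$ acts by $s\mapsto-s$. Let $y(s)$ be the height of the point $s$. We only use points of the right arc, where $y'(s)>0$. The chord from $-s$ to $s>0$ has length $2y(s)$.

For two domains as in Theorem \ref{local} we put $d=f_1^+-f_0^+$. Then $f_1^--f_0^-=-\iota d$, where $\iota=1$ in case (a) and $\iota=0$ in case (b).

\subsection{Wave trace invariants}

\begin{lem}\label{locality}
If two smooth bounded $\cR$-invariant domains coincide in the strip $|y|<Y$, then their twisted wave traces agree on $(-2Y,2Y)$.
\end{lem}

\begin{proof}
The trace is the integral over $P=(x,y)$ of the wave kernel at $(T,P,\cR P)$. By finite propagation speed this kernel vanishes for $|T|<2|y|$, so we may assume $|y|<Y$. A wave issued from $P$ needs time $Y\mp y$ to reach the height $\pm Y$. A disturbance created there needs a further time $Y\pm y$ to reach $\cR P$. Hence the two kernels agree for $|T|<2Y$.
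\end{proof}

Let $N(T;s,s')$ be the kernel of the forward Dirichlet-to-Neumann map of the wave equation in $\Omega$, with the outward normal derivative $\partial_n$. For $T>0$, Green's formula gives
\begin{equation}\label{Nsum}
N(T;s,s')=-\sum_j\frac{\sin\lambda_jT}{\lambda_j}\,\partial_nu_j(s)\,\partial_nu_j(s').
\end{equation}
For $s>0$, the distribution $N(\cdot\,;s,-s)$ is supported in $T\ge2y(s)$. We refer to this as \emph{causality}. For a function $\rho$ on the right arc we define
$$\cA\rho(T)=\int_{s>0}N(T;s,-s)\,\rho(s)\,ds .$$
The next lemma is a twisted form of the variational formula of \cite{HZ1}, with a remainder.

\begin{lem}\label{Taylor}
Fix $\Omega\in\cS$ and $0<y_1<H$. Let $d$ be smooth, even, supported in $[-y_1,y_1]$, and small in $C^3$. Let $\Omega'$ be bounded by the graphs of $f^--\iota d$ and $f^++d$, and put $\rho(s)=d(y(s))y'(s)$. There are $C$ and $l$, independent of $d$, such that for all $\phi\in C_c^\infty(0,2H)$,
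$$\big|\langle W_{\Omega'}-W_\Omega+(1+\iota)\,T\cA\rho,\ \phi\rangle\big|\le C\|d\|_{C^3}^2\|\phi\|_{C^l}.$$
\end{lem}

\begin{proof}
Fix a smooth function $\beta$, even in $y$, that equals $1$ on the right arc and $-\iota$ on the left arc where $|y|\le y_1$. Pull back $-\Delta$ by the maps $(x,y)\mapsto(x+r\,d(y)\beta(x,y),y)$, $0\le r\le1$, and conjugate by the square root of the Jacobian. We get self-adjoint operators $L_r$ with domain $H^2\cap H_0^1(\Omega)$. They commute with $\cR$, and $\|\partial_r^iL_r\|_{H^2\to L^2}\le C\|d\|_{C^3}^i$ for $i=1,2$.

Put $G(z)=\int\phi(T)\cos(T\sqrt z)\,dT$ and write $G(z)=(1+z)^{-2}G_1(z)$. For $i\le2$, the $i$-th derivative in $r$ of $(1+L_r)^{-1}$ is $O(\|d\|_{C^3}^i)$ in Hilbert--Schmidt norm. By the Helffer--Sj\"ostrand formula, that of $G_1(L_r)$ is $O(\|d\|_{C^3}^i\|\phi\|_{C^l})$ in operator norm, for a fixed large $l$. So the second derivative of $\Tr(\cR\,G(L_r))$ is $O(\|d\|^2_{C^3}\|\phi\|_{C^l})$.

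By Hadamard's formula, the first derivative at $r=0$ is
$$-\sum_j\ep_jG'(\lambda_j^2)\int_{\partial\Omega}V(\partial_nu_j)^2\,ds,$$
where $V$ is the outward normal velocity. On the right arc $V=\rho$, and the left arc contributes $\iota$ times as much as the right arc. Since $\ep_j\partial_nu_j(s)=\partial_nu_j(-s)$, formula \eqref{Nsum} shows that this derivative equals $-(1+\iota)\langle T\cA\rho,\phi\rangle$. Taylor's formula finishes the proof.
\end{proof}

\subsection{Heat trace invariants} The twisted heat trace determines the jet of the boundary at the marked point.

\begin{lem}\label{flat}
In the setting of Theorem \ref{local}, if $W_{\Omega_0}=W_{\Omega_1}$ on $(-2Y,2Y)$, then $d$ vanishes to infinite order at $0$.
\end{lem}

\begin{proof}
For an $\cR$-invariant domain $D$ with Dirichlet heat kernel $p_D$, put
$$Z_D(\tau)=\int_Dp_D(\tau;P,\cR P)\,dP .$$
Since $Z_{\Omega_i}(\tau)=(4\pi\tau)^{-1/2}\langle W_{\Omega_i},e^{-T^2/4\tau}\rangle$, we have $Z_{\Omega_1}-Z_{\Omega_0}=O(e^{-a^2/\tau})$ as $\tau\to0^+$, for every $0<a<Y$.

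Suppose that the even function $d$ is not flat at $0$. After exchanging the domains if necessary, $d>0$ on $0<|y|\le a$ for some $a<Y$. The convex domains $D_i=\Omega_i\cap\{|y|<a\}$ then satisfy $D_0\subset D_1$.

Now $p_D(\tau;P,\cR P)$ is $(4\pi\tau)^{-1}e^{-y^2/\tau}$ times the probability that the Brownian bridge from $P$ to $\cR P$ stays in $D$. The reflection principle gives $Z_{\Omega_i}-Z_{D_i}=O(\tau^{-1}e^{-a^2/\tau})$. Choose a small closed disc in $D_1\setminus\overline{D_0}$ on which $|y|<a/2$. For $P$ in this disc, the bridge stays in $D_1$ with probability tending to $1$, by convexity. Since $p_{D_1}\ge p_{D_0}$, we get $Z_{D_1}-Z_{D_0}\ge c\tau^{-1}e^{-a^2/4\tau}$. The three estimates are incompatible.
\end{proof}

\subsection{The Dirichlet-to-Neumann kernel} We recall two known descriptions of $N$.

First fix $s_0>0$ on the right arc. The chord from $-s_0$ to $s_0$ is transversal to the boundary, and all other generalized rays joining these points are longer by a definite amount. By geometrical optics (see \cite{GM, HZ1}), near $(T,s)=(2y(s_0),s_0)$ we have
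\begin{equation}\label{chord}
N(T;s,-s)=\frac1{2\pi}\int e^{i\lambda(T-2y(s))}c(s,\lambda)\,d\lambda,
\end{equation}
where $c$ is a classical elliptic symbol of order $3/2$.

Near the marked point, paths with any number of reflections contribute. Let $0<a_1<a_2<\cdots$ be the zeros of $\Ai(-\omega)$, and define the distribution
$$\Psi(\omega)=-\frac{\Ai'}{\Ai}(-\omega+i0).$$
After a dilation, we assume from now on that the curvature at the marked point is $1$. Then $y(s)=s-s^3/6+O(s^5)$.

\begin{theo}[Melrose--Taylor \cite{MT}; see also \cite{Es, ILLP}]\label{MTthm}
There is a smooth real function $\theta(s,\eta)$, defined near $(0,0)$, with $\theta(s,0)=s$ and $\partial_s\partial_\eta\theta(0,0)=-2^{-1/3}$, that has the following properties. For $s'<s$, the critical value in $\eta>0$ of $\theta(s,\eta)-\theta(s',\eta)+\frac43\eta^{3/2}$ is the length of the chord from $s'$ to $s$. For small $T,s,s'$,
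$$N(T;s,s')=N_0(T;s,s')+2\Re\big(N_1(T;s,s')+N_1(T;-s,-s')\big),$$
where $N_0$ is the kernel of a pseudodifferential operator of order one on $\R\times\partial\Omega$, and
$$N_1=\frac1{4\pi^2}\int_0^\infty\!\!\int e^{i\lambda(T-\theta(s,\eta)+\theta(s',\eta))}\lambda^{5/3}\,\alpha(s,s',\eta,\lambda)\,\Psi(\lambda^{2/3}\eta)\,d\eta\,d\lambda .$$
Here $\alpha$ is a classical symbol of order zero in $\lambda$. It vanishes for $\lambda\le1$ and for $\eta$ outside a prescribed small neighborhood of $0$. Its principal part equals $1$ at $s=s'=\eta=0$.
\end{theo}

This is the formula $N=J(A\Phi_i+B)J^{-1}$ of \cite{MT}, where $\Phi_i=\Ai'/\Ai$, written as a kernel. It comes from the normal derivative of the gliding ray parametrix, which superposes the Airy quasimodes of \cite[Theorem 2.1]{ILLP} divided by $\Ai(-\omega+i0)$. The term $JBJ^{-1}$ and the non-glancing directions make up $N_0$. The two copies of $N_1$ are the two directions of gliding. The constants are fixed by the chord length and by the symbol $\sqrt{\sigma^2-\lambda^2}$ of $N$ in the elliptic region, where $\sigma$ is dual to $s$.

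\section{Proofs of Theorems \ref{main}, \ref{Borg}, and \ref{local}}

All three theorems will follow from a uniqueness property of the linear operator $\cA$.

\begin{prop}\label{linear}
Let $\Omega\in\cS$ and let $s_0\ge0$ be a point of the right arc. Let $\rho$ be a smooth function on this arc that vanishes for $s\le s_0$. Then $\cA\rho$ is smooth on a neighborhood of $(-\infty,2y(s_0)]$. If moreover
\begin{equation}\label{hyp}
\sup_{T\le2y(h)}|\cA\rho(T)|\le C\|\rho\|_{L^1(0,h)}^{3/2}
\end{equation}
for all $h>s_0$ close to $s_0$, then $\rho$ vanishes near $s_0$.
\end{prop}

\subsection*{Comparison with the method of De Simoi--Kaloshin--Wei and Hezari}
The operators of \cite{DKW, He} sum a boundary function, with weights, over the symmetric $q$-periodic orbits through the marked point. In Lazutkin coordinates their leading part is the matrix $[\delta_{q|j}]$. On a suitable weighted space this matrix differs from the identity by less than $\zeta(3)-1$, and closeness to a circle is used to control the remaining terms.

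In $\cA$, the direct chord from $-s$ to $s$ plays the part of the identity. At high frequency the creeping path with $k$ chords has relative weight $k^{-2}$, so our basic inequality is $\zeta(2)-1<1$. At frequencies of order $s^{-3}$ these paths cannot be told apart, and they combine into a single Fourier multiplier. We shall show that this multiplier has no zeros in a half-plane.

We write $I^a$ for fractional integration in $T$ from $-\infty$. Its multiplier is $(i\lambda+0)^{-a}$, and it preserves causality.

\subsection{Proof of Proposition \ref{linear} for $s_0>0$}
Smoothness follows from \eqref{chord} by integration by parts in $s$. By causality, the principal part of $c$ is $c_0(s)(i\lambda)^{3/2}$, with $c_0\neq0$. So $I^{3/2}N(\cdot\,;s,-s)$ is the sum of $c_0(s)\delta(T-2y(s))$ and a causal kernel with at most a logarithmic singularity. Integrating over $T\le2y(h)$, we get, as $h\downarrow s_0$,
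$$\|\rho\|_{L^1(0,h)}\le C\sup_{T\le2y(h)}|\cA\rho|+o(1)\|\rho\|_{L^1(0,h)} .$$
With \eqref{hyp}, this forces $\|\rho\|_{L^1(0,h)}=0$ for $h$ close to $s_0$. \qed

\subsection{The model multiplier}
Let $X$ be the area under the normalized Brownian excursion, and let $M(w)=\mathbb E\,e^{wX}$. It is known \cite{Lo, Ja} that $M$ is entire, that $\mathbb EX=\sqrt{\pi/8}$, and that
$$M(-z)=\sqrt{2\pi}\,z\sum_j\exp(-2^{-1/3}a_jz^{2/3}),\qquad z>0 .$$
By analytic continuation, the function $g(t)=\sum_je^{ita_j}$, defined for $\Im t>0$, extends continuously to $t>0$, and
\begin{equation}\label{Mg}
M\big((1+i)t^{3/2}\big)=2\sqrt\pi\,e^{-3\pi i/4}\,t^{3/2}g(t).
\end{equation}
We define a continuous function $m$ on $\R$, with $m(0)=1$, by
$$m(\xi)=e^{-i\xi/6}M\big((1+i)\sqrt{2\xi}\,\big),\qquad m(-\xi)=\overline{m(\xi)},\qquad\xi\ge0 .$$

\begin{lem}\label{Airy}
For $\xi>0$ we have $m(\xi)/(i\xi)\notin(-\infty,0]$. For $\xi\ge12$ this quotient is bounded, and its real part has a positive lower bound.
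\end{lem}

\begin{proof}
\emph{The range $\xi<12$.} A Brownian bridge on $[0,1]$ is the sum of $6u(1-u)$ times its area and an independent Gaussian process. The area is Gaussian with variance $1/12$. Condition the bridge on the convex event that it stays above $-\ep$. By Pr\'ekopa's theorem, the area then has a density equal to $e^{-6x^2}$ times a log-concave function. As $\ep\to0$ the conditioned bridge converges in law to the excursion \cite{DIM}, so the density of $X$ has the same form.

Tilt the law of $X$ by $e^{\beta X}$. By the Brascamp--Lieb inequality \cite{BL}, the tilted law has variance at most $1/12$. This variance is the derivative of the tilted mean $x_\beta$. Hence $0\le x_\beta-\sqrt{\pi/8}\le\beta/12$ for $\beta\geq 0$.

Take $\beta=\sqrt{2\xi}<\sqrt{24}$. From $\cos x\ge1-x^2/2$ we get
$$\Re\big(e^{-i\beta x_\beta}M((1+i)\beta)\big)\ge M(\beta)(1-\beta^2/24)>0 .$$
Also $0\le\beta x_\beta-\beta^2/12\le\sqrt{3\pi}<\pi$. Since $\xi/6=\beta^2/12$, the number $m(\xi)$ is nonzero and has an argument in $(-\pi/2,3\pi/2)$. This is the claim.

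\emph{The range $\xi\ge12$.} Put $t=(2\xi)^{1/3}$, $\nu=(3\pi)^{-1/3}t$ and $A=\frac{\sqrt3}2\nu^{3/2}$. Then $\nu>1.36$, and by \eqref{Mg},
\begin{equation}\label{mg}
\frac{m(\xi)}{2i\xi}=e^{3\pi i/4-i\pi\nu^3/4}\,\frac{g(t)}A .
\end{equation}
Let $\tilde a_j=(3\pi(4j-1)/8)^{2/3}$. By \cite{PS, Ne}, we have $0\le a_j-\tilde a_j\le\frac5{48}\tilde a_j^{-2}$. Moreover $\sum(4j-1)^{-4/3}\le3^{-4/3}+\frac34 5^{-1/3}<0.67$. So replacing $a_j$ by $\tilde a_j$ changes $g(t)$ by at most $0.12\,\nu$.

We have $t\tilde a_j=f(j)$, where $f(x)=\frac{3\pi\nu}4(4x-1)^{2/3}$. By Poisson summation,
$$\sum_{j\ge1}e^{if(j)}=\sum_{k\in\mathbb Z}\mathcal I_k,\qquad \mathcal I_k=\int_{1/2}^\infty e^{if(x)-2\pi ikx}\,dx,$$
all terms being understood as limits from $\Im t>0$. Fix an integer $J\ge\nu-\frac12$.

For $k<0$ we rotate the path of integration to $\frac12+i\R_+$, and for $k>J$ to $\frac12-i\R_+$. For $r>0$ we have $|e^{if(1/2+ir)}|\le1$ and $|e^{if(1/2-ir)}|\le e^{2\pi\nu r}$. Summing the geometric series gives
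$$\Big|\sum_{k<0}\mathcal I_k\Big|\le\int_0^\infty\frac{dr}{e^{2\pi r}+1}<0.111,\qquad
\Big|\sum_{k>J}\mathcal I_k\Big|\le\int_0^\infty\frac{e^{2\pi(\nu-J)r}dr}{e^{2\pi r}+1}\le\delta,$$
where $\delta=0.25$ is always allowed, and $\delta=0.111$ is allowed if $J\ge\nu$.

For $k=0$ we use the path $(4x-1)^{2/3}=1+ir$, and find
$$|\mathcal I_0|\le\frac38\int_0^\infty e^{-3\pi\nu r/4}\Big(1+\frac{r^2}4\Big)dr\le\frac{0.167}\nu .$$

For $1\le k\le J$ we substitute $4x-1=(\nu p/k)^3$, $q=\sqrt{1+2p}$ and $\sigma=(p-1)q$. With $\Lambda=\pi\nu^3/(4k^2)$, we have
$$f(x)-2\pi kx=\Lambda(1-\sigma^2)-\frac{\pi k}2,\qquad dx=\frac\Lambda{\pi k}\big(\sqrt3+\sigma c\big)d\sigma,\qquad c=1+\frac2{q(q+\sqrt3)} .$$
The function $c$ decreases to $1$. One integration by parts bounds the contribution of $\sigma c$ by $(2c-1)/(2\pi k)$, evaluated at the endpoint $q^2=1+2k/\nu$. Therefore
$$\Big|\mathcal I_k-(-i)^ke^{i\Lambda-i\pi/4}\frac A{k^2}F(r_k)\Big|\le\frac\gamma k,$$
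where $\gamma=0.393$ is always allowed, $\gamma=0.314$ is allowed if $\nu\le2.5$, and
$$F(r)=\frac{e^{i\pi/4}}{\sqrt\pi}\int_{-r}^\infty e^{-i\sigma^2}d\sigma,\qquad r_k=\frac{\sqrt\pi}{2k}(\nu-k)\sqrt{\nu+2k}.$$

For $r\ge0$, the path $\sigma^2=r^2-i\R_+$ gives $|F(-r)|\le\min(\frac12,\frac1{2\sqrt\pi r})$. We also have
$$F(r)=1-F(-r)=\frac12+\frac1{\sqrt\pi}\int_0^re^{i(\pi/4-\sigma^2)}d\sigma .$$
Treating $r\le1.28$ and $r\ge1.28$ separately, we get $|F|\le1.23$. Treating the ranges cut out by $r^2=\pi/2$ and $r^2=3\pi/4$ separately, we get
\begin{equation}\label{ReF}
\Re F(r)\ge\max\Big\{\min\Big(\frac12+\frac r{\sqrt{2\pi}},\,0.81\Big),\ 1-\frac1{2\sqrt\pi\,r}\Big\},\qquad r>0 .
\end{equation}
Inserting these estimates in \eqref{mg} yields
$$\Big|\frac{m(\xi)}{2i\xi}-F(r_1)\Big|\le Q+\frac EA,\qquad Q=\sum_{k=2}^J\frac{|F(r_k)|}{k^2},$$
$$E=0.111+\delta+\frac{0.167}\nu+0.12\,\nu+\gamma\sum_{k=1}^J\frac1k .$$
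We now use the following table.
$$\begin{array}{c|ccc|ccc}
\nu&J&\delta&\gamma&\Re F(r_1)\ge&Q\le&E/A\le\\ \hline
{}[1.36,\,1.5]&1&0.25&0.314&0.733&0&0.700\\
{}[1.5,\,2]&2&0.111&0.314&0.810&0.125&0.619\\
{}[2,\,2.5]&2&0.25&0.314&0.840&0.308&0.472\\
{}[2.5,\,4]&4&0.111&0.393&0.899&0.476&0.412\\
{}[4,\,7]&7&0.111&0.393&0.956&0.630&0.255\\
{}[7,\,\infty)&\lceil\nu\rceil&0.111&0.393&0.982&0.794&0.144
\end{array}$$
In the second and fourth rows we used $|F(r_J)|\le\frac12$, which holds because $r_J\le0$. In the last row we used $\sum_{k\le J}1/k\le1+\log(\nu+1)$. In each row the bound \eqref{ReF} is nondecreasing in $\nu$ and the bound for $E/A$ is decreasing, so both are evaluated at the left endpoint. Every row gives $\Re\big(m(\xi)/2i\xi\big)\ge0.01$, and also $|m(\xi)/2i\xi|\le 3$.
\end{proof}

We shall use Nyman's theorem \cite{Ny}. It states that the right translates of $k\in L^1(0,\infty)$ span a dense subspace of $L^1(0,\infty)$, provided that $0\in\operatorname{supp}k$ and that the Laplace transform of $k$ has no zeros in $\Re z\ge0$.

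\begin{lem}\label{model}
Let $\mu(u)=\frac1{2\pi}\int e^{iu\xi}m(\xi)\,d\xi$. Suppose that $\mu$ is supported in $[0,\infty)$ and is $O(u^{-4/3})$ for large $u$. Let $v$ have bounded $L^2$ norms on unit intervals. If $\mu*v=0$ on $(-\infty,0)$, then $v=0$ on $(-\infty,0)$.
\end{lem}

The two assumptions on $\mu$ will be verified in Section \ref{vertex}.

\begin{proof}
The Laplace transform $\tilde\mu$ is holomorphic in $\Re z>0$. It is continuous and polynomially bounded in $\Re z\ge0$, and $\tilde\mu(i\xi)=m(\xi)$.

For small $c>0$, the values of $m(\xi)/(i\xi+c)$ lie in a compact set $\Sigma$ disjoint from $(-\infty,0]$. Near $\xi=0$ this follows from $m(0)=1$, and elsewhere from Lemma \ref{Airy}. We apply the Phragm\'en--Lindel\"of principle to polynomials in $\tilde\mu(z)/(z+c)$. It shows that this function takes its values in the polynomial hull of $\Sigma$, which is compact and does not contain $0$. So $|\tilde\mu(z)|\ge c'|z+c|$ in $\Re z\ge0$.

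Let $k=\mu*(u^2e^{-u}1_{u>0})$. This function is continuous, since its Fourier transform is integrable, and it is integrable by the decay of $\mu$. Its Laplace transform $2\tilde\mu(z)(1+z)^{-3}$ has no zeros and does not decay exponentially. So Nyman's theorem applies to $k$. For $\phi\in C_c^\infty(0,1)$, the function $v*\phi$ is bounded, and $k*(v*\phi)=0$ on $(-\infty,0)$. Hence $v*\phi=0$ there. As $\phi$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The kernel near the marked point}
Write $\theta(s,\eta)-\theta(-s,\eta)=2s-2^{2/3}s\eta\,\Theta(s,\eta)$, where $\Theta$ is smooth and $\Theta(0,0)=1$. Let $K(\lambda,s)$ be the Fourier transform in $T$ of $2\Re N_1(T;s,-s)$. For small $s>0$ and for $\lambda>0$ we put
$$t=(4\lambda)^{1/3}s,\qquad b_\pm(\lambda,s)=-4\sqrt\pi\,s^{3/2}(i\lambda)^{-1/2}e^{\pm2i\lambda s}K(\lambda,\pm s).$$
We extend $b_\pm$ to $\lambda<0$ by complex conjugation. With $\eta=\lambda^{-2/3}\omega$, we have
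\begin{equation}\label{b}
b_\pm=\frac{e^{3\pi i/4}}{\sqrt\pi}\,t^{3/2}\int e^{\pm it\omega\Theta(\pm s,\eta)}\,\alpha(\pm s,\mp s,\eta,\lambda)\,\Psi(\omega)\,d\omega .
\end{equation}

We say that a function is $O_*(w)$ if it is $O(w)$ together with all its derivatives by $\lambda\partial_\lambda$ and $s\partial_s$. An \emph{elementary term} is a function $e^{i\phi}c$ on $\{t\ge1\}$, where $\phi=O_*(t^3)$ is real and $c=O_*(1)$. An \emph{average} of elementary terms is the integral of a family of them, with uniform bounds, against a fixed finite measure.

\begin{lem}\label{symbol}
The following hold for small $s>0$.
\begin{itemize}
\item[(a)] If $\lambda s\le2$, then $K(\lambda,\pm s)=O_*(\lambda^2)$.
\item[(b)] If $\lambda s\ge1$ and $t\le2$, then $b_+=1+O_*((\lambda s)^{-1/2})+O_*(t)$ and $b_-=O_*(1)$.
\item[(c)] If $t\ge1$, then
$$b_+=t^3\sum_{k\ge1}k^{-2}e_k+t^{5/2}e_+,\qquad b_-=t^{5/2}e_- .$$
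Here the $e_k$ are elementary, uniformly in $k$, and $e_\pm$ are averages of elementary terms. For each fixed $k$,
$$e_k=i(-i)^{k-1}e^{i\lambda(2s-\psi_k(s))}\big(1+O_*(s+t^{-3})\big),$$
where $\psi_k(s)=2s-s^3/(3k^2)+O(s^4)$ is smooth and $\psi_1(s)=2y(s)$.
\item[(d)] As $s\to0$, we have $b_+\to M((1+i)t^{3/2})$, locally uniformly in $t>0$.
\end{itemize}
\end{lem}

\begin{proof}
We expand $\Psi$ by the number of reflections, as in the Airy--Poisson formula of \cite{ILLP}. For $\omega>0$ write $\Ai(-\omega)=\mathfrak m(\omega)\sin(L(\omega)/2)$, with the usual modulus and phase. Thus $L-\frac43\omega^{3/2}-\frac\pi2$ is a symbol of order $-3/2$, and $\mathfrak m'/\mathfrak m$ is a symbol of order $-1$.

Fix a smooth $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and fix a large $\omega_0$. Expanding $\cot(L/2-i0)$ in a geometric series gives
$$\Psi=\Psi_c+\Psi_0+\sum_{k\ge1}\Psi_k,\qquad\Psi_k=i\chi(\omega/\omega_0)\,L'(\omega)\,e^{-ikL(\omega)} .$$
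Here $\Psi_c$ has compact support, and is the sum of an $L^1$ function and the derivative of one. The function $\Psi_0$ is smooth. At infinity it differs by a symbol of order $-1$ from $\Psi_\flat=(-\omega+i0)^{1/2}$. We estimate the contribution of each piece to the integral in \eqref{b}.

\emph{The piece $\Psi_c$.} After at most one integration by parts, it gives $O_*(1)$ for $t\le2$. For $t\ge1$ it gives $t$ times an average of elementary terms.

\emph{The piece $\Psi_0$.} The $\omega$-derivative of the phase is comparable to $t$. So on each dyadic interval in $\omega$, integration by parts gains any power of $1+t|\omega|$. For $t\ge1$ the contribution is therefore $O_*(t^{-\infty})$. For $\lambda s\le2$ the trivial bound $O_*(\lambda)$ suffices.

In the range of (b), the difference $\Psi_0-\Psi_\flat$ contributes $O_*(1+|\log t|)$ to the integral, hence $O_*(t)$ to $b_\pm$. For $\Psi_\flat$ we take $\eta\Theta$ as the variable of integration and Taylor expand the amplitude at $\eta=0$. Since $\int e^{it\omega}\Psi_\flat\,d\omega=\sqrt\pi e^{-3\pi i/4}t^{-3/2}$, this piece contributes $1+O_*(s+(\lambda s)^{-1})$ to $b_+$. It contributes $O_*(1)$ to $b_-$. Note that $s=O(t)$ in this range.

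\emph{The pieces $\Psi_k$, $k\ge1$.} Put $\omega=(t/k)^2x$. In $b_-$, and in $b_+$ outside $\frac18\le x\le\frac12$, the $\omega$-derivative of the total phase has modulus at least $c(t+k\sqrt\omega)$. Repeated integration by parts shows that these parts sum over $k$ to $O_*((1+t)^{-\infty})$. For $t\le2$ nothing else remains, so (a) and (b) are proved.

The remaining part of $b_+$ is supported in $\frac1{16}\le x\le1$, and it vanishes unless $(t/k)^2\ge\omega_0$. Its amplitude in $x$ is $O_*((t/k)^3)$, and its phase is
$$-\frac{k\pi}2+\frac{t^3}{k^2}\Big[x\,\Theta\Big(s,\frac{2^{4/3}s^2x}{k^2}\Big)-\frac43x^{3/2}+O_*\big((k/t)^6\big)\Big].$$
These bounds also hold for the $x$-derivatives. For $\omega_0$ large and $s$ small, the bracket has a single critical point, close to $x=\frac14$ and uniformly non-degenerate. Stationary phase with the large parameter $t^3/k^2$ gives $t^{3/2}k^{-2}$ times an elementary term, uniformly in $k$.

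For fixed $k$, the leading term of the expansion is the one stated in (c), where $\psi_k(s)$ is the critical value of $\theta(s,\eta)-\theta(-s,\eta)+\frac{4k}3\eta^{3/2}$. At the critical point $\sqrt\eta$ is a smooth function of $s$, so $\psi_k$ is smooth. Theorem \ref{MTthm} gives $\psi_1=2y$. This proves (c).

For (d), let $t$ stay in a compact subset of $(0,\infty)$ and let $s\to0$. Then $\Theta\to1$ and $\alpha\to1$, locally uniformly in $\omega$ with all derivatives. The integrations by parts above control the tails uniformly. So the integral in \eqref{b} tends to $\int e^{it\omega}\Psi\,d\omega$. Now $\Psi-\overline\Psi=2\pi i\sum\delta_{a_j}$, and $\overline\Psi$ is the boundary value of a tempered holomorphic function in $\Im\omega>0$. Hence the limit equals $2\pi i\,g(t)$, and (d) follows from \eqref{Mg}.
\end{proof}

We draw three consequences. Note that the phase of an elementary term satisfies $\partial_\lambda\phi=O_*(s^3)$ and $\partial_s\phi=O_*(\lambda s^2)$.

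\emph{Smoothness of $\cA\rho$ when $s_0=0$.} Fix a small $T_0>0$. By Lemma \ref{symbol} and integration by parts in $\lambda$, the terms $N_1$ decay rapidly in $|T|\ge T_0$, uniformly for small $s$. Also $N=0$ for $T<0$. So for all $T<T_0$,
\begin{equation}\label{NK}
N(T;s,-s)=\frac1{2\pi}\int e^{i\lambda T}\big(K(\lambda,s)+K(\lambda,-s)\big)d\lambda+N_2(T,s),
\end{equation}
where $\partial_T^iN_2=O((|T|+s)^{-3-i})$. By causality we may cut off $\rho$ to small $s$. Since $\rho$ is flat at $0$, the term $N_2$ contributes a smooth function. Moreover $\int K(\lambda,\pm s)\rho(s)\,ds=O(\lambda^{-\infty})$. On $t\le2$ this follows from flatness, and on $t\ge1$ from flatness and integration by parts in $s$. This proves the first assertion of Proposition \ref{linear}.

\emph{Pointwise bounds.} Put $B(\cdot,s)=-4\sqrt\pi\,s^{3/2}I^{1/2}N(\cdot\,;s,-s)$ and
$$B^\sharp(T,s)=\frac1{2\pi}\int e^{i\lambda(T-2s)}\chi(|\lambda|s)\,b_+(\lambda,s)\,d\lambda .$$
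Let $0<T<T_0$ and $D=T-2s$. We claim that, for a large constant $C_0$,
\begin{align}
|B(T,s)-B^\sharp(T,s)|&\le Cs^{-1},\label{sharp}\\
|B(T,s)|&\le C\big(s^{-1}+(sD)^{-1/2}+sD^{-4/3}\big)\qquad\text{if }D\ge C_0s^3.\label{tail}
\end{align}
In \eqref{NK}, the term $N_2$ and the frequencies $|\lambda|\le2/s$ contribute $O(s^{-1})$ to $B$, by direct integration. So does $b_-$, by integration by parts, because $T+2s\ge2s$. This gives \eqref{sharp}.

For \eqref{tail}, the constant $1$ in (b) is cut off at $|\lambda|\sim s^{-1}$ and at $|\lambda|\sim s^{-3}$. It contributes $O(s^{-1})+O(s^{-3}(s^3/D)^2)$. For all other terms, integration by parts on each dyadic interval gains any power of $1+|\lambda|D$. The two errors in (b) then give $O((sD)^{-1/2})$ and $O(sD^{-4/3})$. The terms in (c) give $O(s^{-3}(s^3/D)^2)$, which is also $O(sD^{-4/3})$.

\emph{An $L^2$ bound.} Let $e^{i\phi}c$ be elementary, let $h$ be small, and let $w$ be supported in $[h/2,2h]$. Then
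\begin{equation}\label{L2}
\Big\|\int e^{-2i\lambda s+i\phi}c\,w(s)\,ds\Big\|_{L^2(\lambda\ge4h^{-3})}\le C\|w\|_{L^2},
\end{equation}
where $C$ is independent of $h$ and proportional to finitely many of the bounds on $c$. Indeed, insert a smooth cutoff in $\lambda$ and compose with the adjoint. The resulting kernel has phase $(s-s')\Xi$, where $\Xi=2\lambda+O_*(\lambda h^2)$. Take $\Xi$ as the variable of integration and rescale $s$ by $h$. This gives a bounded family of pseudodifferential operators of order zero.

\subsection{Proof of Proposition \ref{linear} for $s_0=0$}\label{vertex}
Put $v=s^{-3/2}\rho$, which is flat at $0$, and
$$\cB v(T)=2\int B(T,s)v(s)\,ds=-8\sqrt\pi\,I^{1/2}\cA\rho(T).$$
Define $\cB^\sharp$ from $B^\sharp$ in the same way. Suppose that $v$ does not vanish on any interval $(0,\ep)$.

\emph{Step 1: rescaling.} Let $e(h)^2=h^{-3}\int_{h-h^3}^h|v|^2ds$. The function $e$ is continuous and $O(h^\infty)$. Let $h_j$ maximize $e(h)h^{-j}$ on $(0,1/j]$. Then $e(h_j)>0$ and
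\begin{equation}\label{max}
e(h)\le e(h_j)(h/h_j)^j,\qquad0<h\le h_j .
\end{equation}
We use the variables $s=h_j+h_j^3u'$ and $T=2y(h_j)+2h_j^3u$, and write $\cB_j^\sharp$ for $\cB^\sharp$ in these variables. Set $v_j(u')=v(s)/e(h_j)$ for $u'<0$, and $v_j=0$ for $u'>0$. Then
\begin{equation}\label{norm}
\|v_j\|_{L^2(-1,0)}=1 .
\end{equation}
By \eqref{max}, the $L^2$ norm of $v_j$ on any fixed unit interval is at most $2$ for large $j$. We pass to a subsequence that converges weakly in $L^2_{\rm loc}$ to a function $v_\infty$.

Let $C_1$ be a large constant and let $R'\ge R+C_1$. We claim that, as $j\to\infty$,
\begin{equation}\label{approx}
\big\|\cB_j^\sharp(1_{(-R',0)}v_j)\big\|_{L^\infty(-R,0)}\le C(R'-R)^{-1/3}+o(1).
\end{equation}
By \eqref{hyp} and \eqref{max}, $\cB v=O(e(h_j)^{3/2})=o(e(h_j))$ for $u<0$. By causality, the region $s>h_j$ does not contribute there.

In the region $s<h_j-R'h_j^3$ we have $D\ge C_0s^3$. Partition this region into intervals $[h-h^3,h]$. On each of them the right side of \eqref{tail} varies by a bounded factor, and the mean of $|v|$ is at most $e(h)$. By \eqref{max}, the contribution of this region, divided by $e(h_j)$, is at most
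$$C\int_0^{h_j-R'h_j^3}\big(s^{-1}+(sD)^{-1/2}+sD^{-4/3}\big)\Big(\frac s{h_j}\Big)^jds\le C_{R}\,j^{-1/2}+C(R'-R)^{-1/3}.$$
On the remaining interval, replacing $B$ by $B^\sharp$ costs $o(1)$, by \eqref{sharp}. This proves \eqref{approx}.

\emph{Step 2: the weak limit vanishes.} Put $\lambda=\xi/(2h_j^3)$, so that $t^3=2\xi(s/h_j)^3$ for $\xi>0$. Then
$$\widehat{\cB_j^\sharp w}(\xi)=\int e^{-i\xi u'}m_j(\xi,u')\,w(u')\,du',\qquad m_j=e^{2i\lambda(y(h_j)-h_j)}\chi(|\lambda|s)\,b_+(\lambda,s).$$
By Lemma \ref{symbol}, for bounded $u'$ we have $|m_j|\le C(1+|\xi|)$. Also $m_j\to m(\xi)$ for each $\xi\ne0$, uniformly for bounded $u'$. So if $w_j\to w$ weakly in $L^2$, with supports in a fixed bounded interval, then $\cB_j^\sharp w_j\to\mu*w$ as distributions.

Apply this first to fixed test functions. Causality and \eqref{sharp} show that $\mu$ is supported in $[0,\infty)$. The bound \eqref{tail} shows that $\mu=O(u^{-4/3})$ for large $u$. Next apply it to \eqref{approx} and let $R'\to\infty$. We get $\mu*v_\infty=0$ on $(-\infty,0)$. By Lemma \ref{model}, $v_\infty=0$.

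\emph{Step 3: the convergence is strong.} Let $\mathcal E(R)=\limsup_j\|v_j\|_{L^2(-R,0)}$, so that $\mathcal E(R)\le C\sqrt R$ for $R\ge1$. Fix $R\ge2$, take $R'=R+C_1$, and put
$$w_j=1_{(-R',0)}v_j,\qquad G_j=\tfrac12(1+\partial_u)^{-1}\cB_j^\sharp w_j .$$
Let $U_{k,j}$ push forward the density $w(u')\,du'$ by the map
$$u'\longmapsto\frac{\psi_k(h_j+h_j^3u')-2y(h_j)}{2h_j^3}.$$
For fixed $k$, this map converges in $C^1[-R',0]$ to a translation. So $U_{k,j}$ preserves $L^2$ norms up to a factor $1+o(1)$. For $k=1$ the map fixes $0$.

Since $w_j\to0$ weakly, the Fourier transforms of $G_j$ and of $U_{k,j}w_j$ tend to $0$ in $L^2(-Z,Z)$ for every $Z$. For $|\xi|>Z$ we use Lemma \ref{symbol}(c) and \eqref{L2}. Let $\mathcal H$ be the unitary multiplier $-i\operatorname{sgn}\xi$. For every $k_0$ we obtain
$$\limsup_j\Big\|G_j-\sum_{k\le k_0}k^{-2}\,\mathcal H^{k-1}U_{k,j}w_j\Big\|_{L^2(\R)}\le\Big(\frac C{k_0}+C_{k_0}Z^{-1/6}\Big)\mathcal E(R').$$
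The first error comes from the terms $k>k_0$. The second comes from $t^{5/2}e_+$ and from the lower order parts of the terms $k\le k_0$. Letting $Z\to\infty$ and then $k_0\to\infty$ gives
\begin{equation}\label{zeta}
\limsup_j\|G_j-U_{1,j}w_j\|_{L^2(\R)}\le(\zeta(2)-1)\,\mathcal E(R').
\end{equation}

In particular $G_j$ is bounded in $L^2(\R)$, and it tends weakly to $0$. By \eqref{approx}, it is bounded in $H^1(-R,0)$. So it tends to $0$ strongly in $L^2(-R,0)$. Restricting \eqref{zeta} to $(-R,0)$, we find
$$\mathcal E(R-1)\le(\zeta(2)-1)\,\mathcal E(R+C_1),\qquad R\ge2 .$$
Since $\zeta(2)-1<1$ and $\mathcal E(R)\le C\sqrt R$, iteration gives $\mathcal E(1)=0$. This contradicts \eqref{norm}. \qed

\begin{rem}
The path with $k$ chords meets the boundary at an angle of about $s/k$. The weight $k^{-2}$ comes from the two normal derivatives in \eqref{Nsum}, so it is specific to the Dirichlet condition.
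\end{rem}

\subsection{Proof of Theorem \ref{local}}
One implication is Lemma \ref{locality}. For the other we pass from the linear problem to the nonlinear one by interpolation, in the spirit of Stefanov--Uhlmann \cite{SU}.

Assume that $W_{\Omega_0}=W_{\Omega_1}$ on $(-2Y,2Y)$, but that $d$ is not identically zero on $[0,Y)$. Let $y_0$ be the least point of its support in $[0,Y)$. Then $d$ is flat at $y_0$. This is clear if $y_0>0$, and it is Lemma \ref{flat} if $y_0=0$. So $d_+=1_{y>0}\,d$ is smooth and vanishes for $y\le y_0$. We work on $\Omega=\Omega_0$, define $s_0$ by $y(s_0)=y_0$, and put $\rho(s)=d_+(y(s))y'(s)$.

Fix $y_1\in(y_0,Y)$. Let $h>s_0$ be close to $s_0$, and put $a=y(h)$. Extend $d_+|_{(-\infty,a]}$ by Seeley's operator \cite{Se}, multiply by a fixed cutoff, and reflect evenly. We get a smooth even function $d_a$, supported in $[-y_1,y_1]$, that equals $d$ on $[-a,a]$. It satisfies $\|d_a\|_{C^3}\le C\|d\|_{C^3[0,a]}$ with $C$ independent of $a$, and this norm tends to $0$ as $h\downarrow s_0$.

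Let $\Omega'$ be the domain built from $d_a$ in Lemma \ref{Taylor}. It coincides with $\Omega_1$ in $|y|<a$. By Lemma \ref{locality}, $W_{\Omega'}=W_{\Omega_1}=W_{\Omega_0}$ on $(-2a,2a)$. Lemma \ref{Taylor} and causality now give
\begin{equation}\label{weak}
|\langle T\cA\rho,\phi\rangle|\le C\|d\|^2_{C^3[0,a]}\|\phi\|_{C^l},\qquad\phi\in C_c^\infty(0,2a).
\end{equation}

Fix a large integer $p$. Choose $\vartheta\in C_c^\infty(1,2)$ with integral $1$ and with vanishing moments of orders $1,\dots,p-1$. Convolution with $\ep^{-1}\vartheta(\cdot/\ep)$ changes a fixed smooth function by $O(\ep^p)$, and it only uses values to the left of the given point. Applying it to $d_+$, we get
$$\|d\|_{C^3[0,a]}\le C\big(\ep^{-4}\|d\|_{L^1(0,a)}+\ep^p\big),\qquad0<\ep<1 .$$
The function $\cA\rho$ is smooth by Proposition \ref{linear}, and it vanishes for $T\le0$. So it is $O(\ep^p)$ for $T\le3\ep$. For $3\ep\le T\le2a$ we apply the same convolution and use \eqref{weak}. This gives
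$$\sup_{T\le2a}|\cA\rho|\le C\big(\ep^{-l-2}\|d\|^2_{C^3[0,a]}+\ep^p\big),\qquad0<\ep<1 .$$
The constants do not depend on $a$. We optimize $\ep$ in each inequality and take $p$ large. Since $\|d\|_{L^1(0,a)}=\|\rho\|_{L^1(0,h)}$, we obtain \eqref{hyp}. By Proposition \ref{linear}, $\rho$ vanishes near $s_0$. This contradicts the choice of $y_0$. \qed

\subsection{Proof of Theorem \ref{Borg}}
The two spectra determine the twisted wave trace. By Theorem \ref{local}, the domains coincide in $|y|<\min(H_0,H_1)$. The width $f_i^+-f_i^-$ is positive on $(-H_i,H_i)$ and tends to $0$ at the endpoints. Hence $H_0=H_1$, and so $\Omega_0=\Omega_1$. \qed

\subsection{Proof of Theorem \ref{main}}
Fix $r$ and $\ep>0$. For $r'$ close to $r$, convexity gives $(1-\ep)\Omega_r\subset\Omega_{r'}\subset(1+\ep)\Omega_r$. By the min-max principle in each parity class, the $j$-th element of $\Spec^\pm(\Omega_r)$ is continuous in $r$. It takes its values in the discrete set $\Spec(\Omega_0)$, so it is constant. Part (a) of Theorem \ref{Borg} gives $\Omega_r=\Omega_0$. \qed

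\begin{thebibliography}{GWW}

\bibitem[Bo]{Bo} G. Borg, \emph{Eine Umkehrung der Sturm--Liouvilleschen Eigenwertaufgabe}, Acta Math. 78 (1946).

\bibitem[BL]{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. 22 (1976).

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \emph{Sur les longueurs des trajectoires p\'eriodiques d'un billard}, in: G\'eom\'etrie symplectique et de contact, Hermann, 1984.

\bibitem[DKW]{DKW} J. De Simoi, V. Kaloshin and Q. Wei, \emph{Dynamical spectral rigidity among $\mathbb Z_2$-symmetric strictly convex domains close to a circle}, Ann. of Math. 186 (2017).

\bibitem[Do]{Do} H. Donnelly, \emph{Spectrum and the fixed point sets of isometries I}, Math. Ann. 224 (1976).

\bibitem[DIM]{DIM} R. Durrett, D. Iglehart and D. Miller, \emph{Weak convergence to Brownian meander and Brownian excursion}, Ann. Probab. 5 (1977).

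\bibitem[Es]{Es} G. Eskin, \emph{Parametrix and propagation of singularities for the interior mixed hyperbolic problem}, J. Analyse Math. 32 (1977).

\bibitem[FKS]{FKS} C. Fierobe, V. Kaloshin and A. Sorrentino, \emph{A billiard table close to an ellipse is deformationally spectrally rigid among dihedrally symmetric domains}, arXiv:2511.20062.

\bibitem[GWW]{GWW} C. Gordon, D. Webb and S. Wolpert, \emph{Isospectral plane domains and surfaces via Riemannian orbifolds}, Invent. Math. 110 (1992).

\bibitem[GM]{GM} V. Guillemin and R. Melrose, \emph{The Poisson summation formula for manifolds with boundary}, Adv. Math. 32 (1979).

\bibitem[He]{He} H. Hezari, \emph{Robin spectral rigidity of strictly convex domains with a reflectional symmetry}, arXiv:1609.01011.

\bibitem[HZ1]{HZ1} H. Hezari and S. Zelditch, \emph{$C^\infty$ spectral rigidity of the ellipse}, Anal. PDE 5 (2012).

\bibitem[HZ2]{HZ2} H. Hezari and S. Zelditch, \emph{One can hear the shape of ellipses of small eccentricity}, Ann. of Math. 196 (2022).

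\bibitem[HL]{HL} H. Hochstadt and B. Lieberman, \emph{An inverse Sturm--Liouville problem with mixed given data}, SIAM J. Appl. Math. 34 (1978).

\bibitem[ILLP]{ILLP} O. Ivanovici, R. Lascar, G. Lebeau and F. Planchon, \emph{Dispersion for the wave equation inside strictly convex domains II: the general case}, Ann. PDE 9 (2023); arXiv:1605.08800.

\bibitem[Ja]{Ja} S. Janson, \emph{Brownian excursion area, Wright's constants in graph enumeration, and other Brownian areas}, Probab. Surv. 4 (2007).

\bibitem[Ka]{Ka} M. Kac, \emph{Can one hear the shape of a drum?}, Amer. Math. Monthly 73 (1966).

\bibitem[Ko]{Ko} I. Koval, \emph{Local strong Birkhoff conjecture and local spectral uniqueness of almost every ellipse}, arXiv:2111.12171.

\bibitem[Lo]{Lo} G. Louchard, \emph{Kac's formula, L\'evy's local time and Brownian excursion}, J. Appl. Probab. 21 (1984).

\bibitem[MT]{MT} R. Melrose and M. Taylor, \emph{Boundary Problems for Wave Equations with Grazing and Gliding Rays}, monograph, available from the second author's web page.

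\bibitem[Ne]{Ne} G. Nemes, \emph{Proofs of two conjectures on the real zeros of the cylinder and Airy functions}, SIAM J. Math. Anal. 53 (2021); arXiv:2010.13069.

\bibitem[Ny]{Ny} B. Nyman, \emph{On the one-dimensional translation group and semi-group in certain function spaces}, thesis, Uppsala, 1950. See also H. G. Dales, \emph{Banach Algebras and Automatic Continuity}, Oxford, 2000, Section 4.7.

\bibitem[OPS]{OPS} B. Osgood, R. Phillips and P. Sarnak, \emph{Moduli space, heights and isospectral sets of plane domains}, Ann. of Math. 129 (1989).

\bibitem[PS]{PS} G. Pittaluga and L. Sacripante, \emph{Inequalities for the zeros of the Airy functions}, SIAM J. Math. Anal. 22 (1991).

\bibitem[PT]{PT} G. Popov and P. Topalov, \emph{From KAM tori to isospectral invariants and spectral rigidity of billiard tables}, arXiv:1602.03155.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Determinants of Laplacians; heights and finiteness}, in: Analysis, et cetera, Academic Press, 1990.

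\bibitem[Se]{Se} R. Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. 15 (1964).

\bibitem[Si]{Si} B. Simon, \emph{A new approach to inverse spectral theory, I}, Ann. of Math. 150 (1999).

\bibitem[SU]{SU} P. Stefanov and G. Uhlmann, \emph{Linearizing non-linear inverse problems and an application to inverse backscattering}, J. Funct. Anal. 256 (2009).

\bibitem[Z1]{Z1} S. Zelditch, \emph{Spectral determination of analytic bi-axisymmetric plane domains}, Geom. Funct. Anal. 10 (2000).

\bibitem[Z2]{Z2} S. Zelditch, \emph{Inverse spectral problem for analytic domains, II: $\mathbb Z_2$-symmetric domains}, Ann. of Math. 170 (2009).

\bibitem[Z3]{Z3} S. Zelditch, \emph{Survey of the inverse spectral problem for the Notices of the ICCM}, arXiv:1504.02000.

\end{thebibliography}

\end{document}
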